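\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\noi{\medskip\noindent}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\sq{\hfill$\square$\par}

\begin{document}
\centerline{\large\bf Condensation and instability of the ground state in $L^2$}
\vskip 3 truemm
\centerline{\large\bf for the cubic Schr\"odinger equation on irrational tori}
\vskip 1 truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on a three dimensional rectangular torus whose squared periods are rationally independent. We prove that arbitrarily close in $L^2$ to any state there start smooth solutions which condense: they come arbitrarily close in $L^2$ to the ground state of the same mass and remain there for an arbitrarily long time. There is no restriction on the size of the data. It follows that the ground state is orbitally unstable in $L^2$, that no nonempty proper closed subset of a sphere of $L^2$ is stable, and that every first integral which is continuous in $L^2$ is a function of the mass. The proof uses nearly resonant modes of high wave number and small total mass, which act repeatedly on the solution and are regenerated after each action.
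\end{abstract}

\noi MSC: Primary 35Q55. Secondary 35B34, 35B35, 37K45.

\noi Key words: Nonlinear Schr\"odinger equation, wave condensation, orbital instability, irrational tori.

\section{Introduction}

This paper deals with the large time behaviour, measured in $L^2$, of the solutions of the equation
\begin{equation}\label{nls}
i\partial_t u=-\Delta u+|u|^2u
\end{equation}
on the torus $\T=\prod_{j=1}^3\R/a_j\mathbb Z$. We assume throughout that
\begin{equation}\label{irr}
a_1^2,\ a_2^2,\ a_3^2\ \hbox{ are linearly independent over }\mathbb Q ,
\end{equation}
which is the case for almost all periods. We give $\T$ the measure one, we denote by $\|\cdot\|$ the norm in $L^2(\T)$, and we let $\Gamma=\prod_j(2\pi/a_j)\mathbb Z$ be the lattice of wave vectors.

Smooth solutions of (\ref{nls}) are global. They conserve the mass $\|u\|^2$ and the excess energy
\begin{equation}\label{W}
W(u)=\|\nabla u\|^2+\tfrac12\left(\|u\|_{L^4}^4-\|u\|^4\right)\geq0 .
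\end{equation}
The latter vanishes only on the constants, which are the ground states and are orbitally stable in $H^1$. Wave turbulence theory and statistical mechanics predict that solutions condense \cite{CJ,DN}. By this one means that the mass accumulates in the ground state, while the excess energy is carried to high wave numbers by a vanishing fraction of the mass. This is a statement of convergence in $L^2$. Since the equation is reversible, it requires the ground state to be unstable in $L^2$. To our knowledge it was not known, on any torus, whether that instability occurs, or equivalently whether solutions can go from a fixed distance to an arbitrarily small distance of the ground state in $L^2$.

The closest results are the following. On the circle the equation is integrable and has infinitely many first integrals which are continuous in $L^2$ \cite{KVZ}. In higher dimensions, plane waves are stable for long times in Sobolev spaces of high order, for most values of the parameters \cite{BFM,FGL}. Transfer of energy to high wave numbers was obtained in \cite{CKSTT} on the square two dimensional torus and in \cite{GG} on irrational ones. Instability in $H^s$, $0<s<1$, of plane waves and of finite gap solutions was proved in \cite{Ha,GH}. In the last two papers the mass which moves is that of the perturbation, so that they give no instability in $L^2$. Finally, a statistical version of the convergence to the ground state was proved in \cite{Ch} for a discretized focusing equation. It concerns invariant measures and not the evolution of given data.

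We now describe the mechanism. Four Fourier modes interact effectively when their wave vectors form a parallelogram which is almost a rectangle. Under (\ref{irr}), the mismatch of their frequencies can be prescribed with arbitrary accuracy by going to high wave numbers. Three of the modes then act as a control on the fourth, as in the method of Agrachev and Sarychev \cite{AS,Sa}. Here however there is no external source. The four masses vary by equal amounts, so that a control of small mass is soon exhausted.

To overcome that difficulty we use chains of reactions
\begin{equation}\label{chain}
z+b_j\longrightarrow l_j+b_{j-1},\qquad l_j+b'_{j-1}\longrightarrow r+b'_j,\qquad 1\leq j\leq J .
\end{equation}
They transfer mass from the mode $z$ to the mode $r$. Each auxiliary mode gains in one reaction what it loses in another, except at the ends of the chains, where only a fraction of order $1/J$ of the flux has to be supplied. A similar cascade is used in optics to go beyond the Manley--Rowe limit \cite{CG}.

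The chains are slow and act only on almost monochromatic modes, while a general solution has no such modes. We therefore use them to prepare a large number of small modes with equally spaced mismatches, whose combined action is a short pulse, and afterwards to collect the mass of those modes. These modes behave like an inhomogeneously broadened medium of two level atoms \cite{AKN}. In this way any finite number of small pulses can be applied to the solution at an arbitrarily small cost in mass, and a variational argument leads to the ground state.

For $A\geq0$ and $k\in\Gamma$, let ${\cal C}_{A,k}=\{Ae^{ik\cdot x+i\theta}:\theta\in\R\}$. All distances below are taken in $L^2$. The main result is the following.

\noi{\bf Proposition 1.1.} {\it Assume (\ref{irr}). Let $u_0\in L^2(\T)$, $A=\|u_0\|$, $k\in\Gamma$ and $\eps>0$. Then there exists $T>0$ such that for every $T'>T$ the equation (\ref{nls}) has a smooth solution $u$ satisfying}
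\begin{equation}\label{main}
\|u(0)-u_0\|<\eps,\qquad {\rm dist}\,(u(t),{\cal C}_{A,k})<\eps\quad\hbox{\it for all }t\in[T,T'] .
\end{equation}

We call a set $S\subset L^2$ stable if for every $\eps>0$ all smooth solutions starting sufficiently close to $S$ remain within $\eps$ of $S$ for $t\geq0$. Let $S_A=\{u:\|u\|=A\}$.

\noi{\bf Proposition 1.2.} {\it Assume (\ref{irr}) and let $A>0$.

(1) For every $u_1\in S_A$ and $\eps>0$, some smooth solution starts within $\eps$ of ${\cal C}_{A,0}$ and later comes within $\eps$ of $u_1$.

(2) The only nonempty closed stable subset of $S_A$ is $S_A$ itself.

(3) Every function on ${\cal C}^\infty(\T)$ which is invariant under (\ref{nls}) and continuous for the $L^2$ norm is a function of $\|u\|$.}

\medskip
The perturbations in (\ref{main}) are small in $L^2$ only. We obtain no bound on their energy or on $T$, and we do not prove that a single solution remains condensed for all times.

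In Section 2 we introduce resonant systems and show that their solutions approximate those of (\ref{nls}). In Section 3 we show that defects in such a system can be removed by adding modes, and we estimate the mass of those modes. In Section 4 we construct the chains and the pulses. Section 5 contains the proofs of Propositions 1.1 and 1.2.

\section{Notation and resonant systems}

We write $\langle f,g\rangle=\int_\T\bar fg$ and $\langle t\rangle=(1+t^2)^{1/2}$. For functions of one real variable, $\|\cdot\|_p$ is the norm in $L^p(\R)$. The function $v=e^{2i\|u\|^2t}u$ satisfies
\begin{equation}\label{v}
i\partial_tv=-\Delta v+g(v),\qquad g(v)=(|v|^2-2\|v\|^2)v ,
\end{equation}
and the Fourier coefficients of $g(v)$ are
\begin{equation}\label{four}
g(v)_k=-|v_k|^2v_k+\sum_{k_1-k_2+k_3=k,\ k_1\neq k_2\neq k_3}v_{k_1}\bar v_{k_2}v_{k_3} .
\end{equation}

We shall use the fact that the Cauchy problem is locally well posed in $H^s(\T)$ for $s>2/3$, with a time of existence depending only on the norm of the data, continuous dependence on the data and propagation of higher regularity \cite{Bo}. The proof is by contraction and applies to (\ref{v}) with a smooth source term. Together with the energy estimate, it shows that smooth solutions are global.

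A {\it network} consists of the {\it low modes} $m\in\Gamma$, of finitely many additional symbols called {\it high modes}, and of finitely many {\it bundles}. A bundle is a finite family of disjoint ordered pairs of modes $(h_j,p_j)$, $j\geq0$, with real numbers $\nu_j$ called detunings. The pair $(h_0,p_0)$ is its base, and $\nu_0=0$. We consider only networks obtained from the low modes by a finite succession of the following two operations.

\noi{\it Star.} Given distinct modes $z_1,\dots,z_n$, $n\geq0$, add a high mode $P$, the centre, and for each $\alpha$ a bundle with base $(z_\alpha,P)$ whose other pairs consist of new high modes.

\noi{\it Ladder.} Given distinct high modes $z,r$, add high modes $b_j,b'_j$ for $0\leq j\leq J$ and $l_j$ for $1\leq j\leq J$. For $1\leq j\leq J$, add the two bundles
$$\{(b_{j-1},z),(b_j,l_j)\},\qquad\{(b'_{j-1},r),(b'_j,l_j)\} .$$

The detunings are arbitrary in both cases. To each high mode we associate a complex function of time, its amplitude, denoted by the same letter. The amplitudes of the low modes are the Fourier coefficients $w_m$ of a function $w(t,x)$. For each mode $b$ we define $B_b$ as a sum over the bundles containing $b$. A bundle contributes
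\begin{equation}\label{B}
2qe^{i\nu_jt}p_j-2|p_j|^2h_j\ \hbox{ to }B_{h_j},\qquad 2\bar qe^{-i\nu_jt}h_j-2|h_j|^2p_j\ \hbox{ to }B_{p_j},
\end{equation}
where $q=\sum_jh_j\bar p_je^{-i\nu_jt}$. The {\it resonant system} of the network is
\begin{align}
i\partial_tw&=-\Delta w+g(w)+\sum_mB_me^{im\cdot x},\label{low}\\
i\dot b&=-|b|^2b+B_b\qquad\hbox{for each high mode }b .\label{high}
\end{align}
The terms (\ref{B}) conserve each $|h_j|^2+|p_j|^2$ as well as $\sum_j|h_j|^2$. Sums $\sum_b$ will always run over the high modes.

We next assign wave vectors to the high modes. A plane is called rational if it is spanned by vectors of $\Gamma$.

\noi{\bf Lemma 2.1.} {\it (1) Let $\xi,\xi'\in\Gamma$. If $\xi\times\xi'$ has no zero coordinate, it lies in no rational plane. If $\xi$ has no zero coordinate, the plane $\xi^\perp$ is not rational.

(2) Let $V$ be a subspace of $\R^3$ contained in no rational plane, let $e\in V$, $y\in\R^3$ and $\delta>0$. Then there are vectors of $\Gamma$ of the form $\tau e+O(1)$, $\tau\to\infty$, at distance less than $\delta$ from $y+V$.}

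\noi{\bf Proof.} \underline{Part (1)}. The vector product of two vectors of $\Gamma$ is a fixed multiple of $(a_jn_j)_j$, with integers $n_j$. The scalar product of two such vectors is proportional to $\sum a_j^2n_jn'_j$, and the first statement follows from (\ref{irr}). If $\xi^\perp$ were rational, $\xi$ would be parallel to such a vector product, which contradicts the first statement.

\underline{Part (2)}. By Kronecker's theorem $V+\Gamma$ is dense. Since $\R^3/\Gamma$ is compact, $V_0+\Gamma$ is $\delta$-dense for some bounded $V_0\subset V$. We apply this to the point $y+\tau e$. \sq

\medskip
We call {\it corner} a triple of consecutive vertices of a quadrilateral $h_j,p_j,p_l,h_l$ formed by two pairs of one bundle.

\noi{\bf Lemma 2.2.} {\it Let a network be given. Retain only the low modes with $|m|\leq M$, where $M$ is so large that all those occurring in bundles are retained. Then for every $N$ one can assign wave vectors $k(b)\in\Gamma$ to the modes, with $k(m)=m$ for low modes, so that the following holds. Let $\Omega=|k|^2$ for high modes and $\Omega=0$ for low modes.

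(a) In each bundle $k(h_j)-k(p_j)$ is independent of $j$, and $\Omega(h_j)-\Omega(p_j)-\nu_j$ is independent of $j$ up to $1/N$.

(b) If $y_1\neq y_2\neq y_3$ are modes which are not all low and do not form a corner, then}
\begin{equation}\label{nr}
|(k(y_1)-k(y_2))\cdot(k(y_3)-k(y_2))|\geq N .
\end{equation}

\noi{\bf Proof.} We identify the modes with their wave vectors and argue by induction on the operations. We write $\simeq$ for equality up to a quantity bounded in terms of the network. Such errors are harmless, since the induction hypothesis is available with any $N$.

At each step we choose one vector of the form $\tau e+O(1)$, with $\tau$ large compared with all previous choices. The new modes differ from that vector by fixed vectors. The product (\ref{nr}) for a triple containing a new mode therefore tends to infinity with $\tau$, unless one of its factors is independent of $\tau$ and orthogonal to $e$. We call such a factor exceptional. We call $e$ generic if it lies in no rational plane and is orthogonal to no nonzero vector of $\Gamma$. A single mode added in a generic direction produces no exceptional factor.

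We shall use the following observation. For a bundle satisfying (a), let $\xi=h_0-p_0$ and $\varphi(y)=\xi\cdot(y-p_0)$. Condition (a) prescribes $\varphi(p_j)$ up to a small error, and it gives $\varphi(p_j)\simeq0$ and $\varphi(h_j)\simeq|\xi|^2$. If $\{y_2,y_3\}$ is a pair of the bundle, the product in (\ref{nr}) is $\pm(\varphi(y_1)-\varphi(y_2))$. Hence (b) holds for all such triples, provided $|\xi|$ is large and $\varphi(y)$ is far from $0$ and $|\xi|^2$ for all $y$ outside the bundle. For the modes $y$ already chosen, this is (b) for the triples $(y,p_0,h_0)$ and $(y,h_0,p_0)$. Those are not corners, since in both operations a base is not a side of a quadrilateral of another bundle.

\underline{Stars}. We choose $P$ in a generic direction. Then $\xi_\alpha=z_\alpha-P$ has no zero coordinate and is parallel to no other difference of modes. We add the pairs $(p+\xi_\alpha,p)$ one at a time, using Lemma 2.1 with $V=\xi_\alpha^\perp$ to obtain (a). We take $e\in V$ parallel to no vector of $\Gamma$, and orthogonal only to those which are parallel to $\xi_\alpha$. It then remains true that the only differences parallel to any $\xi_\beta$ come from the pairs of the corresponding bundle. The exceptional factors thus come from pairs of the bundle being constructed, and the observation applies.

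\underline{Ladders}. We choose $b_0$ and then $b'_0$ in generic directions, and then $l_1,\dots,l_J$ in succession. We put $\xi_j=b_{j-1}-z$ and $\xi'_j=b'_{j-1}-r$, so that
$$b_j=l_j+\xi_j,\qquad b'_j=l_j+\xi'_j,\qquad D_j\equiv\xi'_j-\xi_j=b'_0-b_0+j(z-r) .$$
Condition (a) requires $l_j$ to be close to a line of direction $e_j=\xi_j\times D_j$.

Consider a finite set of formal expressions $X=X_0+nb_0+n'b'_0+\sum_hn_hl_h$, with $X_0\in\Gamma$ and integer coefficients. We take it to contain all differences of modes and the three basis vectors of $\Gamma$. We claim that, if the successive values of $\tau$ are large enough, then
\begin{equation}\label{det}
e_j\cdot X=\det(\xi_j,D_j,X)\neq0
\end{equation}
whenever $X$ involves no $l_h$ with $h\geq j$ and is not formally a combination of $\xi_j$ and $\xi'_j$. Applied to the basis vectors, (\ref{det}) shows that $e_j$ lies in no rational plane, so that $l_j$ can be chosen by Lemma 2.1.

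We prove the claim by induction on $j$. For $j=1$ we subtract from $X$ a combination of $\xi_1,\xi'_1$ so that $X\in\Gamma\setminus\{0\}$, and (\ref{det}) follows from the choice of $b_0,b'_0$. For $j\geq2$ we subtract multiples of $\xi_j$ and $D_j$ so that $X$ involves neither $l_{j-1}$ nor $b'_0$. With $l_{j-1}=\tau e_{j-1}+O(1)$, the determinant is then $\tau\det(e_{j-1},D_j,X)+O(1)$, and it suffices that $D_j\times X\neq0$. If $X$ involves some $l_h$, this follows from the choice of the last one, whose direction is not that of a lattice vector. Otherwise $X=X_0+nb_0\neq0$, and it follows from the choice of $b'_0$.

Inspection of the coefficients of $b_0,b'_0$ and of the $l_h$ shows that the only differences of modes preceding $l_j$ which are formal combinations of $\xi_j,\xi'_j$ are $\pm(b_{j-1}-z)$ and $\pm(b'_{j-1}-r)$. By (\ref{det}), the exceptional factors at step $j$ therefore come from the pairs of the two new bundles or from $\{b_j,b'_j\}$. By the observation, it remains to show that
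\begin{equation}\label{five}
\xi_j\cdot\xi'_j,\quad\xi_j\cdot D_j,\quad\xi'_j\cdot D_j,\quad D_j\cdot(y-b_j),\quad D_j\cdot(y-b'_j)
\end{equation}
are large, for all modes $y$ preceding $l_j$.

For $1\leq h<j$ we have $D_j\cdot e_h=(j-h)(z-r)\cdot e_h\neq0$ by (\ref{det}). The first three quantities are thus large by the choice of $l_{j-1}$ if $j\geq2$, and by that of $b'_0$ if $j=1$. Next, (a) gives
$$|b'_j|^2-|b_j|^2\simeq E_j\equiv|b'_0|^2-|b_0|^2+j(|z|^2-|r|^2) ,$$
and therefore
$$2D_j\cdot(y-b_j)\simeq|y+D_j|^2-|y|^2-E_j,\qquad-2D_j\cdot(y-b'_j)\simeq|y-D_j|^2-|y|^2+E_j .$$
If $y$ is $l_h$, $b_h$ or $b'_h$ with $1\leq h<j$, both are large by the choice of $l_h$. If $y$ precedes $b'_0$, the first is $2b'_0\cdot(y-b_0+j(z-r))$ plus terms independent of $b'_0$, with a nonzero coefficient, and the second grows like $2|b'_0|^2$. If $y=b'_0$, the first grows like $2|b'_0|^2$ and the second is $-2jb_0\cdot(z-r)$ plus terms independent of $b_0,b'_0$. All the quantities (\ref{five}) are therefore large. \sq

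\medskip
The next lemma is an averaging result of the same kind as in \cite{CKSTT}.

\noi{\bf Lemma 2.3.} {\it Let $(w,b)$ solve (\ref{low}) (\ref{high}) in $[0,T]$ with $w\in{\cal C}([0,T],H^2)$, and let $\delta>0$. Then (\ref{v}) has a smooth solution $v$ such that $\|v(t)-w(t)\|^2\leq\sum_b|b(t)|^2+\delta$ for all $t\in[0,T]$.}

\noi{\bf Proof.} Let ${\cal A}\supset H^2$ be the algebra of functions with summable Fourier coefficients, on which $e^{it\Delta}$ is isometric. Let $\Pi_M$ be the projection on $|m|\leq M$. With the wave vectors of Lemma 2.2, which are distinct by (\ref{nr}), we define
$$V=\Pi_Mw+\sum_bb(t)\,e^{ik(b)\cdot x-i\Omega(b)t} .$$
This function is bounded in ${\cal A}$ uniformly in $M$ and $N$. We expand $g(V)$ by (\ref{four}). The terms containing only low modes add up to $g(\Pi_Mw)$, and $g(\Pi_Mw)-\Pi_Mg(w)\to0$ in ${\cal C}([0,T],{\cal A})$ as $M\to\infty$. The diagonal terms of the high modes and the corners reproduce the remaining terms of (\ref{low}) (\ref{high}), with an error $O(1/N)$ by (a). Each of the other terms oscillates in the Duhamel integral with frequency $2(k_1-k_2)\cdot(k_3-k_2)+O(M^2)$. For fixed $M$ they are finite in number and contribute $O(1/N)$ after an integration by parts.

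Taking $M$ and then $N$ large, we see that $V$ satisfies the integral form of (\ref{v}) up to an arbitrarily small error in ${\cal C}([0,T],{\cal A})$. By Gronwall's inequality, the solution with $v(0)=V(0)$ remains arbitrarily close to $V$. \sq

\section{The removal of defects}

For arbitrary smooth amplitudes, we call $i\dot b+|b|^2b-B_b$ the {\it defect} of the high mode $b$. To remove a defect $F$ of $b$ means to add bundles which contribute $F$ to $B_b$. In this section we do that with bundles containing many small pairs. In the limit those pairs satisfy the linear system
\begin{equation}\label{lin}
i\partial_th=2q(t)e^{i\nu t}p,\qquad i\partial_tp=2\bar q(t)e^{-i\nu t}h ,
\end{equation}
which depends on the parameter $\nu\in\R$. Let ${\cal X}=\{f:\langle t\rangle^3f\in H^2(\R)\}$.

\noi{\bf Lemma 3.1.} {\it There are absolute constants $c,C>0$ with the following properties.

(1) Let $q,\Phi\in H^1(\R)$ with $\|q\|_1+\|q\|_2\leq c$, and let $\delta>0$. Then (\ref{lin}) has two solutions $(h^\iota,p^\iota)$, $\iota=1,2$, whose values at $t=-\infty$ are in ${\cal C}_0^\infty(\R_\nu)$, such that
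$$\sum_\iota\int(|h^\iota|^2+|p^\iota|^2)\,d\nu\leq C\|\Phi\|_{H^1}+\delta ,$$
and such that $\widetilde\Phi(t)=\sum_\iota\int h^\iota\bar p^\iota e^{-i\nu t}d\nu$ satisfies $\|\widetilde\Phi-\Phi\|_{H^1}\leq\delta$.

(2) If in addition $q,\Phi\in{\cal C}_0^\infty((0,1))$ and $\|q\|_{H^1}\leq c$, one can also ensure that $\|\widetilde\Phi-\Phi\|_{\cal X}\leq\delta$.}

\noi{\bf Proof.} The functions $\sigma=\sum h^\iota\bar p^\iota$ and $n=\sum(|p^\iota|^2-|h^\iota|^2)$ satisfy
$$\partial_t\sigma=-2iqe^{i\nu t}n,\qquad\partial_tn=-8\im(qe^{i\nu t}\bar\sigma) .$$
We solve that system with data $(\sigma_0,0)$ at $t=-\infty$. With $\hat\sigma(t,\tau)=\int\sigma e^{-i\nu\tau}d\nu$ and similarly for $n$, it becomes
\begin{align*}
\partial_t\hat\sigma(t,\tau)&=-2iq(t)\,\hat n(t,\tau-t),\\
\partial_t\hat n(t,\tau)&=4i\left(q(t)\,\overline{\hat\sigma(t,t-\tau)}-\bar q(t)\,\hat\sigma(t,t+\tau)\right).
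\end{align*}
By Gronwall's inequality $\sup_t\|\hat n(t)\|_{H^1}\leq C\|q\|_1\|\hat\sigma_0\|_{H^1}$. Furthermore
$$\widetilde\Phi(t)=\hat\sigma(t,t)=\hat\sigma_0(t)+({\cal K}\hat\sigma_0)(t),\qquad({\cal K}\hat\sigma_0)(t)=-2i\int_{-\infty}^tq(t')\,\hat n(t',t-t')\,dt' .$$
We estimate the integral and its derivative by Minkowski's inequality. The derivative contains the additional term $-2iq(t)\hat n(t,0)$, which is controlled by $\|q\|_2$. Thus the real linear operator ${\cal K}$ has norm at most $1/2$ in $H^1$ if $c$ is small.

In case (2) the same holds in ${\cal X}$. Indeed only reflections and translations by at most one occur, and the additional terms in the second derivative are multiples of $\dot q\,\hat n$, $q\,\partial_t\hat n$ and $q\,\partial_\tau\hat n$, taken at $(t,0)$.

We can therefore solve $(1+{\cal K})\hat\sigma_0=\Phi$ and then, by density, replace $\sigma_0$ by a function in ${\cal C}_0^\infty$ with an arbitrarily small error. We have $\|\sigma_0\|_1\leq C\|\hat\sigma_0\|_{H^1}$. Finally we take a real $a\in{\cal C}_0^\infty$, positive on the support of $\sigma_0$, with $a^2\geq|\sigma_0|$ and with $\int a^2$ close to $\|\sigma_0\|_1$. The data $(\sigma_0/2a,a)$ and $(a,\bar\sigma_0/2a)$ have the required properties. \sq

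\medskip
For $L\geq1$ we define
$$|f|_L=\|f(L\cdot)\|_1+\|f(L\cdot)\|_2,\qquad[f]_L=\|f(L\cdot)\|_1+\|f(L\cdot)\|_{H^1} .$$
Let $s_\alpha$ be the amplitudes of finitely many distinct high modes, let $F_\alpha$ be smooth functions, and let $Z=\sum\bar s_\alpha F_\alpha$. We say that the family $(s_\alpha,F_\alpha)$ is {\it admissible}, with parameters $0<\rho\leq1\leq L$, if for all $\alpha$ and $t$
\begin{equation}\label{adm}
\rho L|s_\alpha|_L+\rho^{-1}L[F_\alpha]_L\leq c_0,\qquad|Z(t)|+\Big|\int_{-\infty}^t\im Z\Big|\leq c_0\rho^2/L ,
\end{equation}
where $c_0\leq1/4$ is a sufficiently small absolute constant. Its {\it cost} is
\begin{equation}\label{cost}
\kappa=\rho^2+\rho^{-1}\sum_\alpha[F_\alpha]_L .
\end{equation}
In particular, if $[s_\alpha]_1\leq1$ and $\sum[F_\alpha]_1\leq\eta$ with $\eta$ below an absolute constant, the family is admissible with $L=1$, $\rho=\eta^{1/3}$ and cost $2\eta^{2/3}$. We then call it {\it small}.

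A {\it pseudo-solution} consists of a network, of smooth amplitudes $b$ defined on $\R$, and of a smooth solution $w$ of (\ref{low}) for $t\geq0$. We require that for $t\geq0$ the defect of each high mode be the sum of the functions $F_\alpha$ attached to it in finitely many admissible families. The cost $\kappa$ of the pseudo-solution is the sum of the costs of those families. By (\ref{adm}),
\begin{equation}\label{mass}
|{\cal M}(t)-{\cal M}(0)|\leq\kappa,\qquad\hbox{where }\ {\cal M}=\|w\|^2+\sum_b|b|^2 .
\end{equation}

\noi{\bf Proposition 3.1.} {\it Let $(w,b)$ be a pseudo-solution of cost at most $\kappa$, $\kappa>0$, and let $T>0$. Then (\ref{v}) has a smooth solution $v$ such that
$$\|v(t)-w(t)\|^2\leq\sum_b|b(t)|^2+C\kappa$$
for all $t\in[0,T]$, where $C$ is an absolute constant.}

\noi{\bf Proof.} For each admissible family we add a star on the modes $s_\alpha$. We define the amplitude of its centre and two functions $\Phi_\alpha,q_\alpha$ by
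\begin{equation}\label{P}
i\dot P=-|P|^2P+\bar Z/\bar P,\quad|P(-\infty)|=\rho,\qquad\Phi_\alpha=\frac{F_\alpha}{2P},\quad q_\alpha=s_\alpha\bar P+\Phi_\alpha .
\end{equation}
Then $|P|^2=\rho^2-2\int_{-\infty}^t\im Z$. By (\ref{adm}), $\rho/2\leq|P|\leq2\rho$, and the derivative of $e^{-i\rho^2t}P$ is bounded by $C\rho/L$. Hence
$$L|q_\alpha|_L\leq Cc_0,\qquad[e^{i\rho^2t}\Phi_\alpha]_L\leq C\rho^{-1}[F_\alpha]_L .$$
After a translation of $\nu$ by $\rho^2$ and a dilation of time by $L$, Lemma 3.1 applies to $(q_\alpha,\Phi_\alpha)$. It yields solutions of (\ref{lin}) of total mass at most $C\rho^{-1}[F_\alpha]_L+\delta$, with $\|\widetilde\Phi_\alpha-\Phi_\alpha\|_\infty\leq C\delta$.

For $\beta>0$ we put in the bundle with base $(s_\alpha,P)$ the pairs with detunings $\nu_j=j\beta^2$ and amplitudes $\beta(h^\iota,p^\iota)(t,\nu_j)$, where $\nu_j$ runs over the support. The sum of $h\bar pe^{-i\nu_jt}$ over those pairs is a Riemann sum, which tends to $\widetilde\Phi_\alpha$ uniformly in $[0,T]$ as $\beta\to0$. If it were equal to $\Phi_\alpha$, then by (\ref{B}) and (\ref{P}) the defect $F_\alpha$ would be removed, $P$ would have no defect, and each of the $O(\beta^{-2})$ other new modes would have a defect $O(\beta^3)$. The defects of the enlarged system are therefore arbitrarily small in $L^\infty([0,T],\ell^2)$ if $\delta$ and then $\beta$ are small. The total mass of the new modes is at most $C\kappa$.

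The number of bundles does not depend on $\delta$ and $\beta$. By (\ref{B}), the nonlinear terms of (\ref{low}) (\ref{high}) are thus Lipschitz on bounded sets of $H^2\times\ell^2$, uniformly in $\delta$ and $\beta$. By Gronwall's inequality there is an exact solution of the resonant system arbitrarily close to the one just constructed. We conclude by Lemma 2.3. \sq

\medskip
The condition (\ref{adm}) requires the amplitudes to be integrable in time. Other modes can be acted upon through three intermediate ones.

\noi{\bf Lemma 3.2.} {\it Let $z$ be a low or high mode. Let $F=\sum F_n$ be a finite sum of smooth functions supported in intervals of length two, and let $\eta=\sum\|F_n\|_{{\cal C}^2}^{1/3}$. Assume that $|z|+|\dot z|\leq C_1$ within distance one of those intervals. If $\eta$ is sufficiently small, one can add stars which contribute $F$ to $B_z$, whose amplitudes have compact support and total mass $O(\eta^2)$, and whose defects form a small family of cost $O(\eta^{2/3})$. The constants depend only on $C_1$.}

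\noi{\bf Proof.} For each $n$ we add a bundle $\{(z,s_1),(s_3,s_2)\}$ with zero detuning. With $\eta_n=\|F_n\|_{{\cal C}^2}^{1/3}$ and a cut-off $\chi$ equal to one on the support of $F_n$, we take
\begin{equation}\label{triple}
s_1=s_2=\eta_n\chi,\qquad s_3=F_n/2\eta_n^2 .
\end{equation}
The contribution to $B_z$ is $2s_1\bar s_2s_3=F_n$. The three amplitudes and their defects are $O(\eta_n)$ in ${\cal C}^1$. \sq

\section{Slow transfers of mass and pulses}

In this section we remove defects which are not small, at an arbitrarily small cost. The necessary mass is borrowed from a fixed high mode $r$, the {\it reservoir}. We fix a compact interval ${\cal I}\subset(0,\infty)$ in which $|r|$ will be kept.

Let $z\neq r$ be a high mode and let $I$ be an interval. We say that a defect $fz$ of $z$ is {\it slow} in $I$, with parameters $(\lambda,C_1)$, if the following holds. The length of $I$ is at most $C_1/\lambda$, the function $f$ is supported in $I$ at distance at least $\lambda^{-2/5}$ from its ends, and in $I$
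\begin{equation}\label{slow}
i\dot z=(f_1-|z|^2)z,\quad C_1^{-1}\leq|z|\leq C_1,\quad|\partial_t^nf|+|\partial_t^nf_1|\leq C_1\lambda^{1+2n/5}
\end{equation}
for $0\leq n\leq2$ and for some function $f_1$.

\noi{\bf Lemma 4.1.} {\it Let $C_1,\delta>0$. There exists $\lambda_0>0$, depending only on $C_1$, $\delta$ and ${\cal I}$, with the following property. Let $fz$ be slow in $I$ with $\lambda\leq\lambda_0$. Assume that $|r|\in{\cal I}$ and
\begin{equation}\label{r}
i\dot r=-|r|^2r-f|z|^2/\bar r
\end{equation}
in $I$. Then one can add ladders on $(z,r)$, with amplitudes supported in $I$, which contribute $fz$ to $B_z$ and $-f|z|^2/\bar r$ to $B_r$, and whose defects form an admissible family of cost at most $\delta$.}

\noi{\bf Proof.} Let $K$ be a large integer and let
$$J=K^2,\qquad\gamma=(\lambda/J)^{1/3},\qquad L=K/\gamma .$$
We first fix $K$ and then let $\lambda\to0$, so that $L\ll\lambda^{-2/5}$ and $\lambda L^2\to0$. The constants $C$ depend only on $C_1$ and ${\cal I}$.

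By a partition of unity we split $f$ into at most $C/\lambda L$ pieces. They are supported in intervals of length $L$ with bounded overlap, and their derivatives of order $n\leq2$ are bounded by $C\lambda L^{-n}$. We use one ladder for each piece, which we again denote by $f$. Let $\chi$ be a cut-off at scale $L$, equal to one on the corresponding interval. Let $\omega$ and $\omega'$ be the values of $|z|^2$ and $|r|^2$ at its centre. We take $\omega$ as the detuning of the pairs $(b_j,l_j)$ and $\omega'$ as that of the pairs $(b'_j,l_j)$. Let $\tilde z=e^{-i\omega t}z$ and $\tilde r=e^{-i\omega't}r$. On the support of $\chi$, by (\ref{slow}) and (\ref{r}),
\begin{equation}\label{zt}
|\partial_t^n\tilde z|+|\partial_t^n\tilde r|\leq C\lambda L^{2-n},\qquad n=1,2 .
\end{equation}
By (\ref{B}), the first bundle of index $j$ contributes
$$2\tilde zb_j\bar l_j,\qquad2b_{j-1}\bar b_jl_je^{i\omega t},\qquad2\bar{\tilde z}b_{j-1}l_j,\qquad2\tilde zb_j\bar b_{j-1}$$
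to $B_{b_{j-1}}$, $B_z$, $B_{b_j}$ and $B_{l_j}$ respectively, and similarly for the second one. We write $-\tilde z/\tilde r=\mu^2e^{i\zeta}$ with $\mu>0$ and $\zeta$ real and smooth, and we define
\begin{equation}\label{lad}
l_j=l=\frac{f\tilde z}{2J\gamma^2},\qquad b_j=\gamma\chi e^{i\theta},\qquad b'_j=\gamma\mu\chi e^{i\theta'+ij\zeta},
\end{equation}
where $\dot\theta=-4\re(\tilde z\bar l)$ and $\dot\theta'=-4\re(\tilde r\bar le^{i\zeta})$. Substitution shows that the contributions to $B_z$ and $B_r$ are the required ones, that $B_{l_j}=0$, and that
$$B_{b_j}=-\dot\theta\,b_j,\qquad B_{b'_j}=-\dot\theta'\,b'_j\qquad\hbox{for }0<j<J .$$

We now estimate the defects. We have $|\partial_t^nl|\leq C\gamma L^{-n}$ and $|\dot\theta|+|\dot\theta'|\leq C\gamma$, and the phases $\theta,\theta'$ are locally constant where $\dot\chi\neq0$. The defects of the $l_j$, and those of $b_j,b'_j$ for $0<j<J$, consist of three kinds of terms. Those containing $\dot l$ or $\dot\chi$ have norm $[\cdot]_L$ at most $C\gamma/L$. The cubic terms have norm at most $CK\gamma^3$. Those containing $\dot\mu$ or $j\dot\zeta$ have norm at most $CJK\gamma\lambda L$, by (\ref{zt}). The last two bounds are $o(\gamma/L)$. The four modes with $j=0$ or $j=J$ have an additional defect, bounded by $C\gamma^2$ and of norm at most $CK\gamma^2$. Summing over all modes and all ladders, we obtain
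$$\sum_\alpha[F_\alpha]_L\leq\frac C{\lambda L}\left(\frac{J\gamma}L+K\gamma^2\right)\leq CK^{-2} .$$

We take $\rho=c_1/K$ with $c_1$ small. Since $L|s_\alpha|_L\leq CK$ and $L[F_\alpha]_L\to0$, the first condition in (\ref{adm}) holds. The bundles conserve $\sum|b_j|^2$ and $\sum|b'_j|^2$, and $B_{l_j}=0$, so that $2\int_{-\infty}^t\im Z=\sum|s_\alpha(t)|^2$. For fixed $K$ this is $O(\gamma^2)$, while $Z=O(\gamma^3)$ and $\rho^2/L$ is of order $\gamma$. The second condition therefore holds for small $\lambda$. The cost is at most $C/K$. \sq

\medskip
We shall say that a slow defect has cost at most $\delta$ if $\lambda\leq\lambda_0$. Note that (\ref{r}) gives $\partial_t|r|^2=-2|z|^2\im f$, so that the reservoir loses exactly the mass which the defect gives to $z$.

\noi{\bf Remark 4.1.} A free oscillation $z_0e^{i|z_0|^2t}$ can be switched on in a finite time at an arbitrarily small cost. We take $z=\varrho\exp(i\int\varrho^2)$ with a suitable constant phase. The modulus $\varrho$ first rises from zero to a small value in unit time, and then rises to $|z_0|$ as a smooth function of $\lambda t$. Then $i\dot z+|z|^2z=i(\dot\varrho/\varrho)z$. The first part of this function is removed by Lemma 3.2, and the second part is slow. The oscillation is switched off in the same way.

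\medskip
We now show that the modes used in Proposition 3.1 to remove a small family can be prepared from the reservoir and returned to it.

\noi{\bf Proposition 4.1.} {\it Let $(s_\alpha,F_\alpha)$ be a small family of cost $\kappa$, with $s_\alpha,F_\alpha\in{\cal C}_0^\infty((0,1))$, and let $\delta>0$. Then one can add stars, with amplitudes supported in some interval $[-T_0,T_0]$, with the following properties.

(1) They contribute $F_\alpha$ to $B_{s_\alpha}$ and nothing to the other existing modes.

(2) The total mass of the new modes is at most $C\kappa$ at all times, with $C$ absolute.

(3) Their defects are sums of admissible families and of slow defects in disjoint subintervals of $[-T_0,T_0]$, with total cost at most $\delta$.}

\noi{\bf Proof.} \underline{The modes}. We define $P,\Phi_\alpha,q_\alpha$ by (\ref{P}). Since $\rho[s_\alpha]_1\leq\rho$ is small, Lemma 3.1, part (2) applies, and we use it with an accuracy $\delta_1$ to be chosen small. We mostly omit the indices $\alpha$ and $\iota$. As before, we add a star with centre $P$ and pairs $(\beta h,\beta p)$ with detunings $\nu_j=j\beta^2$, in a compact interval containing the support of the data. To each of its bundles we add one more pair $(h_*,p_*)$ with zero detuning. We shall choose that pair so that the function $q$ in (\ref{B}) is exactly $q_\alpha$.

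We then add two stars on the modes $h$, with centres $G_+$ and $G_-$. Each of their bundles contains one pair $(\beta y,\beta d)$ besides its base, with a detuning $\omega$ depending on $\nu$. The first star serves to empty the modes $h$ after time one, and the second one to fill them before time zero. We shall have $G_+=y_+=0$ for $t\leq1$ and $G_-=y_-=0$ for $t\geq0$, so that each of those stars contributes nothing at those times. We describe the construction for $t\geq0$ and drop the index $+$. That for $t\leq0$ follows by reversing time and taking complex conjugates.

By Remark 4.1 we switch $G$ on in $[1,1+T_1]$, we keep $G=\rho e^{i\rho^2t}$ during a time $S/\beta$, and we switch it off in a further time $T_1$. Here $T_1$ and $S$ do not depend on $\beta$. Let $t_\beta=1+2T_1+S/\beta$. We define $h,p,y,d$ for each $\nu$ by requiring their defects to vanish:
\begin{equation}\label{sys}
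\begin{aligned}
i\dot h&=2qe^{i\nu t}p+2\beta Ge^{-i\omega t}y\bar d-\beta^2(|h|^2+2|p|^2)h,\\
i\dot p&=2\bar qe^{-i\nu t}h-\beta^2(|p|^2+2|h|^2)p,\\
i\dot y&=2\beta\bar Ge^{i\omega t}hd-\beta^2|y|^2y,\\
i\dot d&=2\beta Ge^{-i\omega t}\bar hy-\beta^2|d|^2d .
\end{aligned}
\end{equation}
The values of $h,p$ at $t=0$ are those of Lemma 3.1. We take $y(1)=0$, $d(1)=d_0>0$ and $\omega=\rho^2+\beta\omega_1$.

\underline{Choice of $d_0$ and $\omega_1$}. We want $h(t_\beta)=0$. For $t\geq1$ we have $q=0$. We write $h=h(1)H$ and $y=h(1)Y$. The system for $(H,Y,d)$ then depends on $\nu$ only through $a=|h(1)|^2$ and $a'=|p(1)|^2$, which remain in a compact set. As $\beta\to0$, $H(t_\beta)$ converges, with all its derivatives in $(a,a',d_0,\omega_1)$ and locally uniformly, to the value $H(S)$ for the system
\begin{equation}\label{lim}
i\partial_\tau H=2\rho Y\bar d,\qquad i\partial_\tau Y=\omega_1Y+2\rho Hd,\qquad i\partial_\tau d=2\rho a\bar HY
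\end{equation}
with data $(1,0,d_0)$. Here $\tau=\beta t$, and a factor $e^{-i\omega_1\tau}$ has been included in $Y$.

For $\omega_1=0$ and $d_0^2>a$, the solution of (\ref{lim}) is
$$H=\cos\theta,\qquad Y=-i\sin\theta,\qquad d=(d_0^2-a\sin^2\theta)^{1/2},\qquad\partial_\tau\theta=2\rho d .$$
There is a unique $d_0$ such that $\theta(S)=\pi/2$. It depends smoothly on $a$ and satisfies $d_0^2\leq a+(\pi/4\rho S)^2$. At that point $\partial H(S)/\partial d_0$ is real and nonzero. Furthermore $\omega_1|Y|^2+4\rho\re(\bar YHd)$ is conserved by (\ref{lim}) and vanishes initially. Differentiating in $\omega_1$, we obtain
$$\im\,\partial H(S)/\partial\omega_1=(4\rho\,d(S))^{-1}\neq0 .$$
By the implicit function theorem, for small $\beta$ there are functions $d_0,\omega_1$ of $(a,a')$, close to the previous values and with all derivatives bounded uniformly in $\beta$, such that $H(t_\beta)=0$. Then $h=0$ for $t\geq t_\beta$. If $S$ is large enough, the bound on $d_0$ and Lemma 3.1 show that the modes introduced so far have total mass at most $C\kappa$.

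\underline{The pair $(h_*,p_*)$}. Let $\Phi^\beta=\beta^2\sum_{\iota,j}(h\bar p)(t,\nu_j)e^{-i\nu_jt}$. This function vanishes for $|t|\geq t_\beta$. By (\ref{sys}), $h\bar p$ and its time derivatives are smooth and compactly supported in $\nu$, with bounds uniform in $t$ and $\beta$. Since $\beta^2t_\beta\to0$, summation by parts gives $|\partial_t^n\Phi^\beta|\leq C\langle t\rangle^{-4}$ for $n\leq2$, uniformly in $\beta$. On bounded intervals $\Phi^\beta$ tends to $\widetilde\Phi$ in ${\cal C}^2$. Hence $\|\Phi-\Phi^\beta\|_{\cal X}\leq2\delta_1$ for small $\beta$. We take
$$p_*=\delta_1^{1/2}\langle t\rangle^{-2}\chi,\qquad h_*=\delta_1^{-1/2}\langle t\rangle^2(\Phi-\Phi^\beta) ,$$
where $\chi\in{\cal C}_0^\infty$ is equal to one in $[-t_\beta,t_\beta]$ and has bounded derivatives. The function $q$ of the bundle is then $s_\alpha\bar P+\Phi_\alpha$, as announced. This proves (1) and shows that $P$ has no defect. The amplitudes $h_*,p_*$ and their defects are $O(\delta_1^{1/2})$ in the norm $[\cdot]_1$. They form a small family whose cost tends to zero with $\delta_1$.

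\underline{The defect of $G$}. In addition to the terms treated in Remark 4.1, it contains
$$F_G=-2\beta^3\sum h\bar yd\,e^{i\omega t} ,$$
where the sum has $O(\beta^{-2})$ terms. Let $I$ be the interval of length $S/\beta$ in which $|G|=\rho$. There $F_G=fG$ with $|\partial_t^nf|\leq C\beta^{1+n}$. We multiply $F_G$ by a cut-off supported in $I$, which vanishes within $\beta^{-2/5}$ of the ends and equals one beyond twice that distance. The result is a slow defect with $\lambda=\beta$ and with $C_1$ independent of $\beta$.

The remainder is supported within $C\beta^{-2/5}$ of the times $1$ and $t_\beta$. There $y$ or $h$ is $O(\beta^{3/5})$, so that the remainder is $O(\beta^{8/5})$ in ${\cal C}^2$. Lemma 3.2 applies to it with
$$\eta\leq C\beta^{-2/5}\beta^{8/15}=C\beta^{2/15} .$$
Both costs tend to zero with $\beta$.

\underline{Conclusion}. We fix successively $\delta_1$, $S$, the switching of $G_\pm$, and $\beta$. For large $|t|$ the amplitudes $s_\alpha,h,h_*,p_*,G_\pm$ vanish, and so do all the terms (\ref{B}) of the new bundles. The finitely many modes $P,p,y_\pm,d_\pm$ then oscillate freely. By Remark 4.1, we switch them on one at a time in the past and off one at a time in the future, at an arbitrarily small total cost. \sq

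\noi{\bf Remark 4.2.} The construction can be translated in time. A translation multiplies the factors $e^{i\nu_jt}$ by constant phases. These are absorbed in the first members of the new pairs, in the order in which the stars were added.

\section{The condensation of solutions}

In this section we prove Propositions 1.1 and 1.2. We fix a smooth $u_0$ with $\|u_0\|=A>0$, a number $\eps>0$, and ${\cal I}=[\eps,A+3\eps]$. Let ${\cal R}$ be the set of functions $w$ occurring in pseudo-solutions of cost strictly less than $\eps^2$ such that
$$w(0)=u_0,\qquad\|w(t)\|\leq A\ \hbox{ for all }t,\qquad|r(0)|=2\eps ,$$
in which $r$ has no defect and all other high modes have amplitudes with compact support in $(0,\infty)$. That set contains the solution of (\ref{v}) with data $u_0$. Every $w\in{\cal R}$ solves (\ref{v}) for large $t$. The constant values of $\|w\|$ and $W(w)$ at those times will be called its final values.

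If a source $F$ is added to the right hand side of (\ref{v}), then
\begin{equation}\label{var}
\partial_t\|w\|^2=2\im\langle w,F\rangle,\qquad\partial_tW(w)=2\im\langle W'(w),F\rangle ,
\end{equation}
where $W'(w)=-\Delta w+(|w|^2-\|w\|^2)w$. Let $F$ be a bounded trigonometric polynomial in $x$ of fixed degree, and let the data be bounded in $H^1$. Then in unit time $w$ remains bounded in $H^1$ and $\partial_tw$ in $H^{-1}$, so that the solutions are equicontinuous in $L^2$ and in $L^3$.

\noi{\bf Lemma 5.1.} {\it Let $F(t,x)$ be a trigonometric polynomial with coefficients in ${\cal C}_0^\infty((0,1))$, and let $W_0>0$. There exists $\eta_0>0$ such that the following holds for $0<\eta\leq\eta_0$. Let $w\in{\cal R}$ have a final value of $W$ at most $W_0$, and let $t_n\to\infty$. Let $w^n$ be equal to $w$ for $t\leq t_n$ and solve (\ref{v}) with the source $\eta F(t-t_n,x)$ for $t\geq t_n$. If $\|w^n(t)\|\leq A$ for all $t$ and $n$, then $w^n\in{\cal R}$ for infinitely many $n$.}

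\noi{\bf Proof.} We produce each Fourier component of the source by three modes as in (\ref{triple}), with a cut-off supported in $(t_n,t_n+1)$. After translation by $t_n$, their amplitudes $s_\alpha$ do not depend on $n$. Their defects $F_\alpha^n$ depend on $n$ only through finitely many of the functions $w^n_m(t_n+t)$, $0\leq t\leq1$, and they do so in an affine way. By the previous remarks these functions are bounded in ${\cal C}^1$ in terms of $A,W_0,F$, and their derivatives are equicontinuous. The families $(s_\alpha,F^n_\alpha)$ are therefore small, with cost $\kappa=O(\eta^{2/9})$. We choose $\eta_0$ so that the mass of the $s_\alpha$ and the bound $C\kappa$ of Proposition 4.1 add up to at most $\eps^2$.

Along a subsequence the $F^n_\alpha$ converge in ${\cal C}^1$. We fix $n_0$ in that subsequence so large that for $n\geq n_0$ the differences $F^n_\alpha-F^{n_0}_\alpha$ form a small family of cost at most $\delta$. We apply Proposition 4.1 to $(s_\alpha,F^{n_0}_\alpha)$ and translate the result by $t_n$. We take $n$ so large that all previous high modes other than $r$ vanish for $t\geq t_n-T_0$.

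We continue $r$ by (\ref{r}) in the intervals of the slow defects, and by $i\dot r=-|r|^2r$ elsewhere. The slow defects then only exchange mass with $r$, so that (\ref{mass}) holds before the ladders are added. For small $\delta$ it gives
\begin{equation}\label{res}
2\eps^2\leq|r|^2+\|w^n\|^2-A^2\leq5\eps^2 .
\end{equation}
Hence $r$ exists for all times and $|r|\in{\cal I}$. We finally remove the slow defects by Lemma 4.1. The cost has increased by at most $2\delta$, and it remains less than $\eps^2$ if $\delta$ is small. \sq

\noi{\bf Proposition 5.1.} {\it For every $\delta>0$ there exists $w\in{\cal R}$ such that ${\rm dist}\,(w(t),{\cal C}_{A,0})<\delta$ for all sufficiently large $t$.}

\noi{\bf Proof.} Consider the closure in $[0,A]\times[0,\infty)$ of the set of final values $(\|w\|,W(w))$, $w\in{\cal R}$. Let $W_*$ be the least value of the second coordinate on that closure, and let $A_*$ be the largest number such that $(A_*,W_*)$ belongs to it. We take a sequence $w_j\in{\cal R}$ whose final values tend to $(A_*,W_*)$, and we use Lemma 5.1 with $W_0=W_*+1$.

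By (\ref{W}), the $w_j(t)$ are uniformly bounded in $H^1$ for large $t$. Let $\psi_j$ be any limit point in $L^2$ of $w_j(t)$ as $t\to\infty$, and let $\psi$ be any limit point of the $\psi_j$. Then $\psi\in H^1$ and $\|\psi\|=A_*$. Since the limit points are arbitrary, it suffices to prove that $\psi\in{\cal C}_{A,0}$. We may assume that $\psi_j\to\psi$.

We first show that $\psi$ is constant. If it is not, then
$$\langle W'(\psi),\psi\rangle=\|\nabla\psi\|^2+\|\psi\|_{L^4}^4-\|\psi\|^4>0 .$$
We take a trigonometric polynomial $\xi$ so close to $\psi$ in $H^1$ that $\re\langle W'(w),\xi\rangle$ and $\re\langle w,\xi\rangle$ are positive at $w=\psi$. On bounded sets of $H^1$ both functions are continuous for the $L^2$ norm, so that they are bounded below by a positive constant near $\psi$. Let $F=-i\phi(t)\xi$, where $0\leq\phi\leq1$, $\phi\neq0$, and $\phi$ is smooth and supported in $(0,t_*)$. By equicontinuity, if $t_*$ is small, the solutions with source $\eta F$, $\eta\leq1$, which start close enough to $\psi$ remain in that neighbourhood during the time $t_*$. By (\ref{var}) their mass does not increase, and $W$ decreases by at least $c\eta$ for some $c>0$.

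We fix $\eta\leq\min(\eta_0,1)$. For large $j$ we apply Lemma 5.1 to $w_j$, along a sequence of times at which $w_j$ tends to $\psi_j$. We obtain elements of ${\cal R}$ whose final value of $W$ is less than $W_*$, which is a contradiction.

We next show that $A_*=A$. Assume that $A_*<A$, and write $\psi=A_*e^{i\theta}$. Let $F=i\phi(t)e^{i\theta+iA_*^2t}$, with $0\leq\phi\in{\cal C}_0^\infty((0,1))$ and $\int\phi=1$. The solution with data $\psi$ and source $\eta F$ is independent of $x$, and its modulus is $A_*+\eta\int_0^t\phi+O(\eta^2)$ for $0\leq t\leq1$. We fix $\eta\leq\eta_0$ so small that this modulus remains less than $A$ and that its final value $A'$ is larger than $A_*$.

By interpolation and by continuous dependence in $H^{3/4}$, the solutions whose data are bounded in $H^1$ and tend to $\psi$ in $L^2$ converge to that solution in ${\cal C}([0,1],H^{3/4})$. Since $W'$ vanishes on the constants, their variation of $W$ tends to zero by (\ref{var}). Lemma 5.1, applied to the $w_j$ as above, then yields elements of ${\cal R}$ whose final values tend to $(A',W_*)$. This contradicts the definition of $A_*$. \sq

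\noi{\bf Proof of Proposition 1.1.} The case $A=0$ is trivial. By density we may assume that $u_0$ is smooth. By the Galilean transformation $u\mapsto e^{ik\cdot x-i|k|^2t}u(t,x-2kt)$ we may assume that $k=0$.

By Proposition 5.1 there exist $w\in{\cal R}$ and $T$ such that for $t\geq T$
$${\rm dist}\,(w(t),{\cal C}_{A,0})<\eps,\qquad A^2-\|w(t)\|^2\leq\eps^2 ,$$
and such that $r$ is the only nonzero high mode at those times. By (\ref{mass}), $|r(t)|^2\leq6\eps^2$ for $t\geq T$. Proposition 3.1 in the interval $[0,T']$ yields a smooth solution $v$ of (\ref{v}) with $\|v(t)-w(t)\|\leq C\eps$ for $t=0$ and for $T\leq t\leq T'$, where $C$ is absolute. The function $u=e^{-2i\|v\|^2t}v$ solves (\ref{nls}) and satisfies (\ref{main}) with $\eps$ replaced by $(C+1)\eps$. \sq

\noi{\bf Proof of Proposition 1.2.} \underline{Part (1)}. We apply Proposition 1.1 to $u_0=\bar u_1$ with $k=0$, and we consider the solution $\bar u(T-t)$.

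\underline{Part (2)}. Let $S\subset S_A$ be nonempty, closed and stable. By Proposition 1.1 applied to a point of $S$, the distance from $S$ to the compact set ${\cal C}_{A,0}$ is zero, so that $S$ meets it. Since ${\cal C}_{A,0}$ is a single periodic orbit, it is contained in $S$. By Part (1), every point of $S_A$ then belongs to $S$.

\underline{Part (3)}. Such a function is constant on the orbit ${\cal C}_{A,0}$. By Proposition 1.1 and continuity, it takes the same value at every smooth $u_0$ of norm $A$. \sq

\end{document}
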